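\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hh}{\mathbf{h}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}}
\newcommand{\eop}{\hfill$\square$\medskip}

\title{\sc The singular set of stationary Yang-Mills fields in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a stationary Yang-Mills field on a Riemannian five-manifold has at most countably many singular points. This is the five-dimensional case of Tian's conjecture that the singular set has codimension at least five. The corresponding statement for harmonic and Dirac-harmonic maps is false. We also prove that, away from a countable set, the blow-up locus of a sequence of smooth Yang-Mills connections in dimension five consists of geodesics of constant multiplicity. The proofs combine a sharp curvature estimate outside thin tubes with a convexity property of the stress-energy tensor.
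\end{abstract}

\section{Introduction}

Above its critical dimension a conformally invariant variational problem has singular solutions, and its regularity theory rests on an $\eps$-regularity theorem in a scale-invariant Morrey space. For harmonic maps this theorem is due to Evans \cite{Ev} and Bethuel \cite{Be}. Rivi\`ere and Struwe \cite{RS} reproved it using a Coulomb gauge. Sharp and Zhu \cite{SZ} developed that method to obtain smooth estimates for Dirac-harmonic maps, in the interior in all dimensions and at a free boundary in dimension two. They name partial regularity for stationary solutions as the next step.

When a monotonicity formula is available, $\eps$-regularity shows that the singular set is a null set in the codimension in which bubbles concentrate. The main question is then whether stationary solutions gain one further dimension, as minimisers do \cite{SU}. For harmonic maps they do if the target contains no harmonic two-sphere \cite{Lin}. In general they do not. Jiang, Li and Yu \cite{JLY} recently constructed stationary harmonic maps from flat three-dimensional domains into smooth compact targets whose singular sets are Cantor sets of Hausdorff dimension one. Taking the spinor to be zero gives the same examples for Dirac-harmonic maps.

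The question remains for the Yang-Mills functional, the problem in which the Coulomb gauge method originated. In this paper we show that there the answer is the opposite one, in the first dimension in which the question arises.

Let $(M,g)$ be a smooth Riemannian manifold of dimension five, and let $G$ be a compact Lie group with a fixed invariant inner product on its Lie algebra. For a connection $A$ with curvature $F=F_A$ we write
\[
|F|^2=\sum_{i<j}|F_{ij}|^2,\qquad P_A(v,w)=\langle \iota_vF,\iota_wF\rangle,\qquad T_A=|F|^2g-2P_A .
\]
Following \cite{Ti,TT}, a \emph{stationary Yang-Mills field} is a smooth solution of $d_A^*F_A=0$ on a $G$-bundle over $M\setminus S$, where $S$ is closed with locally finite $\cH^1$-measure, such that $F_A\in L^2_{loc}(M)$ and
\begin{equation}\label{stat}
\int_M\langle T_A,\nabla X\rangle\,dV=0
\end{equation}
for all smooth compactly supported vector fields $X$ on $M$. By Price's monotonicity formula \cite{Pr} the density
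\[
\Theta(x)=\lim_{r\to0}\frac1r\int_{B_r(x)}|F_A|^2\,dV
\]
exists at every point. The basic regularity theorem is the following; see also \cite{MR}.

\begin{thm}[Tao-Tian \cite{TT}]\label{thm:TT}
There is $\eps_*=\eps_*(G)>0$ such that if $A$ is a stationary Yang-Mills field on an open subset of $\R^5$ and $\Theta(x)<\eps_*$, then near $x$ the connection $A$ is gauge equivalent to one that extends smoothly across $S$.
\end{thm}

We discard removable points, so that
\begin{equation}\label{gap}
\Theta\geq\eps_*\quad\text{on }S,
\end{equation}
and we call $S$ the \emph{singular set}. For a general metric we take \eqref{gap}, with some $\eps_*>0$, as part of the definition. A covering argument gives $\cH^1(S)=0$.

Tian \cite[Chapter 6]{Ti} conjectured that the singular set of a stationary Yang-Mills field has codimension at least five. For minimisers in dimension five, Petrache and Rivi\`ere \cite{PR} proved that the singular points are isolated. For general stationary fields we know of no earlier improvement on $\cH^1(S)=0$. Our main result is the following.

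\begin{thm}\label{thm:main}
The singular set $S$ of a stationary Yang-Mills field on a Riemannian five-manifold is at most countable. More precisely, for each $\Lambda<\infty$ there is $\eps=\eps(G,\eps_*,\Lambda)>0$ such that every $x\in S$ with $\Theta(x)\leq\Lambda$ has a neighbourhood in which all other singular points have density at most $\Theta(x)-\eps$.
\end{thm}

\begin{rmk}
The metric need not be analytic. We assume no stability or self-duality, and nothing about the set of energies of Yang-Mills connections on $S^4$. By the second assertion, a point of density at most $\Lambda$ in the $k$-th derived set of $S$ has density at least $\eps_*+k\eps$. So locally $S$ disappears after isolated points have been deleted finitely many times.
\end{rmk}

Singular connections also arise as limits of smooth ones, and such limits are not known to be stationary. Let $A_i$ be smooth Yang-Mills connections over $M$ with locally uniformly bounded energy. By the compactness theorem of Uhlenbeck and Nakajima \cite{Na,Ti}, there are a subsequence and a closed set $S$, the \emph{blow-up locus}, with the following properties.
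\begin{itemize}
\item Up to gauge, $A_i$ converges locally smoothly on $M\setminus S$ to a Yang-Mills connection $A$.
\item The measures $|F_{A_i}|^2dV$ converge to a Radon measure $\mu$.
\item At each $x\in S$ one has $\lim_{r\to0}r^{-1}\mu(B_r(x))\geq\eps_*$, where $\eps_*>0$ depends only on $G$.
\end{itemize}
Tian \cite{Ti} proved that $S$ is rectifiable, and Naber and Valtorta \cite{NV} identified the energy lost along $S$ with that of bubbles. In dimension five we can say more.

\begin{thm}\label{thm:limit}
There is a closed, at most countable set $S_0\subset S$ such that every point of $S\setminus S_0$ has a neighbourhood in which $S$ is a geodesic arc, $|F_A|$ is bounded, and
\[
\mu=|F_A|^2\,dV+c\,\cH^1|_S
\]
for a constant $c>0$.
\end{thm}

In particular the limit connection has locally bounded curvature outside a countable set.

By reflection we also obtain a result at a flat free boundary. Put $B_1^+=\{x\in\R^5:|x|<1,\ x_5\geq0\}$ and $\Gamma=B_1^+\cap\{x_5=0\}$.

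\begin{cor}\label{cor:free}
Let $A$ be a Yang-Mills connection on $B_1^+$ with $F_A\in L^2$, smooth up to $\Gamma$ outside a relatively closed set $S$ with $\cH^1(S)<\infty$. Suppose that $\iota_{\partial_5}F_A=0$ on $\Gamma\setminus S$, and that \eqref{stat} holds for all smooth compactly supported vector fields on $B_1^+$ that are tangent to $\Gamma$. Then, after local gauge transformations, $A$ is smooth up to $\Gamma$ outside a countable set.
\end{cor}

The idea of the proofs is as follows. Suppose that two singular points of nearly equal density are close together. The energy between them is then concentrated in a thin tube, of radius $h$ say, about the geodesic that joins them. The second moment $I(t)$ of the cross-sections of this tube has size $h^2$. Stationarity says that $I$ is convex, up to an error equal to the energy in the shell where the tube is cut off from the surrounding field.

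If the surrounding field has size $\eta\ll1$, the scale-invariant curvature at distance $r$ from the axis should behave like $h^2/r^2+\eta r^2$. Cutting off near $r=\sqrt h$ then makes the error $o(h^2)$, however small $h$ is compared with $\eta$. A convex function which is nonnegative and vanishes at both ends is zero, so $h=0$. The exponent $2$ is needed exactly. For harmonic maps the corresponding behaviour is $h/r+\eta r$, and the error $\eta h$ can exceed $h^2$. This is consistent with \cite{JLY}.

\begin{rmk}
Several ingredients are classical. Sharp decay on four-dimensional annuli is due to R\aa de \cite{Ra}, following Uhlenbeck \cite{Uh}, and Theorem \ref{thm:tail} is a five-dimensional counterpart. Its proof uses the refined Kato inequality \cite{Ra,CGH} and an eigenvalue bound of Gallot and Meyer \cite{GM}. The second moment identity is the analogue of the computation behind Allard's tilt-excess estimate \cite{Al}. Regions in which energy concentrates along a plane were analysed in \cite{Lin,Ti,NV}.
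\end{rmk}

\begin{rmk}
We do not prove that $S$ is locally finite, and we do not prove Tian's conjecture in dimensions above five. There the second moment is subharmonic rather than convex, which is not enough to control its zero set.
\end{rmk}

\paragraph{Layout of the paper}
Section \ref{sec:pde} contains the curvature estimate outside a thin tube. Section \ref{sec:fields} introduces a class of objects containing both stationary fields and limits of smooth connections. In Section \ref{sec:sing} we prove a theorem on pairs of singular points, Theorem \ref{thm:two}, and deduce the results stated above. The appendix records three elementary inequalities.

\section{Supporting PDE results}\label{sec:pde}

We use coordinates $x=(z,t)\in\R^4\times\R$ and call $\{z=0\}$ the \emph{axis}. Indices $a,b$ refer to $z$, and $g_0$ is the Euclidean metric. A metric $g$ is \emph{$\kappa$-flat} if
\begin{equation}\label{flat}
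g_{ia}z^a=\delta_{ia}z^a,\quad |g-g_0|\leq\kappa|z|^2,\quad|\partial g|\leq\kappa|z|,\quad|\partial^kg|\leq\kappa\ \ (2\leq k\leq6).
\end{equation}
These are the properties of Fermi coordinates about a geodesic at a small scale; the first is the Gauss lemma. They are preserved when we magnify about a point of the axis. We write
\[
E=\iota_{\partial_t}F,\qquad Z=\{|z|\leq1,\ |t|\leq2\}.
\]
In this section constants depend only on $G$.

\begin{thm}\label{thm:tail}
There are $\eps_0,\eta_0\in(0,1/100)$ and $C<\infty$ with the following property. Let $g$ be $\eps_0$-flat on $Z$ and let $0<h<1$. Let $A$ be a smooth Yang-Mills connection on $Z\cap\{|z|\geq h\}$ with $|z|^2|F|\leq\eps_0$.

\emph{(i)} For $h\leq|z|\leq1$ and $|t|\leq3/2$,
\begin{equation}\label{crude}
|z|^2|F|\leq C\sigma(|z|),\qquad\text{where }\ \sigma(r)=(h/r)^{1/2}+r^{3/2}.
\end{equation}

\emph{(ii)} Suppose in addition that $\sqrt h\leq\eta\leq\eta_0$, that $|F|\leq\eta$ on $Z\cap\{|z|\geq\eta\}$, and that
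\begin{equation}\label{kin}
\int_{Z\cap\{h\leq|z|\leq\sqrt h\}}|E|^2\leq h^2 .
\end{equation}
Then for $4h\leq r\leq1$,
\begin{equation}\label{sharp}
\Big(r\int_{\{|z|=r,\,|t|\leq1\}}|F|^2\Big)^{1/2}\leq C\Big(\frac{h^2}{r^2}+h\min\Big\{1,\Big(\frac{\sqrt h}r\Big)^{2/3}\Big\}+\eta^{2/3}r^2\Big).
\end{equation}
\end{thm}

We first note that $E$ satisfies interior estimates of its own. Set
\[
N(r,t)=\{(z,t'):r/2\leq|z|\leq2r,\ |t'-t|\leq r\},\qquad e(r,t)^2=\frac1r\int_{N(r,t)}|E|^2 .
\]

\begin{lemma}\label{lem:E}
Let $r\leq1/2$, let $g$ be $\frac1{100}$-flat on $N(r,t)$, and let $A$ be a smooth Yang-Mills connection there with $r^2|F|\leq1$. At points $(z,t)$ with $|z|=r$, and for $k=0,1,2$,
\[
r^{2+k}|\nabla^kF|\leq C,\qquad r^{2+k}|\nabla^kE|\leq C\big(e(r,t)+r^2\big).
\]
\end{lemma}

\pf{Lemma \ref{lem:E}}
The bounds for $F$, and likewise for its third derivatives, are the standard interior estimates for Yang-Mills connections of bounded curvature. They hold on the ball of radius $r/4$ about the given point.

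In the Weitzenb\"ock formula for $\nabla^*\nabla F$ the quadratic term is a multiple of $\sum_k[F_{ik},F_{kj}]$. Contracting with $\partial_t$ gives
\[
\nabla^*\nabla E=F\#E+R,\qquad R=\mathrm{Rm}\#F+\nabla\partial_t\#\nabla F+\nabla^2\partial_t\#F ,
\]
where $\#$ denotes bilinear contractions. By \eqref{flat}, $|R|+r|\nabla R|\leq Cr^{-2}$. This is a linear elliptic system for $E$, and its coefficients are bounded at scale $r$ in a radial gauge. Schauder estimates give the claim.\eop

\subsection{Proof of Theorem \ref{thm:tail}}

Put $f=|F|^2$. For a $\kappa$-flat metric, the Bochner formula and Lemma \ref{lem:kato} give
\begin{equation}\label{bochner}
\Delta_gf\geq2|\nabla F|^2-C(|F|+\kappa)f,\qquad|\nabla f|^2\leq3f|\nabla F|^2 .
\end{equation}
Hence $u=|F|^{2/3}$ satisfies, where it is positive,
\begin{equation}\label{sub}
\Delta_gu\geq-C(|F|+\kappa)u .
\end{equation}
The constants in the first three steps do not depend on $\eps_0$, which is decreased finitely many times.

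\medskip\noindent\emph{Step 1: a pointwise bound.}
Let $R_\pm$ be the Euclidean distance to $(0,\pm2)$. For the Euclidean Laplacian $\Delta_0$,
\[
\Delta_0\big(|z|^{-b}R_\pm^{-c}\big)=\Big(-\frac{b(2-b)}{|z|^2}+\frac{c(c-3+2b)}{R_\pm^2}\Big)|z|^{-b}R_\pm^{-c}.
\]
Take $(b,c)=(5/3,0)$ and $(b,c)=(1/3,1)$. In both cases $b(2-b)=5/9$ and the second term is nonpositive. So for small $\eps_0$ the function
\[
v=h^{1/3}|z|^{-5/3}+5|z|^{-1/3}\big(R_+^{-1}+R_-^{-1}\big)
\]
satisfies $\Delta_gv\leq-\frac12|z|^{-2}v$. By \eqref{sub}, $\Delta_gu\geq-C\eps_0|z|^{-2}u$.

On the boundary of $Z\cap\{|z|\geq h\}$ we have $u\leq\eps_0^{2/3}|z|^{-4/3}\leq\eps_0^{2/3}v$. If $C\eps_0<1/2$, the quotient $u/v$ has no positive interior maximum. Thus $u\leq\eps_0^{2/3}v$ throughout, and
\begin{equation}\label{crude2}
|z|^2|F|\leq C\eps_0\sigma(|z|)\qquad\text{for }|t|\leq3/2 .
\end{equation}
This proves (i). Since $\int_h^1\sigma(r)\,dr/r\leq C$, the potentials $C\eps_0\sigma$ appearing below satisfy the hypothesis of Lemma \ref{lem:ode}, in the variable $s=\log r$, once $\eps_0$ is small.

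\medskip\noindent\emph{Step 2: decay of the whole curvature.}
Fix a cut-off function $\chi(t)$ with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-5/4,5/4)$. Put $\varphi=\chi^6$ and
\[
Q(r)=\iint\varphi(t)f(r\omega,t)\,d\omega\,dt,\qquad a(r)=r^2Q(r)^{1/2},
\]
where $\omega\in S^3$. The left side of \eqref{sharp} is at most $Ca(r)$.

With $k^{ij}=g^{ij}-\delta^{ij}$ we have
\[
\Delta_gf=\Delta_0f+\partial_i(k^{ij}\partial_jf)+O(|z|)|\nabla f| .
\]
By the Gauss lemma the vector field $k^{ij}\partial_jf$ is tangent to the cylinders $\{|z|=r\}$. We may therefore integrate by parts on each cylinder, which gives
\[
Q''+\frac3rQ'\geq\iint\varphi\,\Delta_gf-C\iint(\varphi+|\dot\varphi|)|\nabla f|-\iint|\ddot\varphi|f .
\]
By \eqref{bochner}, \eqref{crude2} and Young's inequality,
\[
Q''+\frac3rQ'\geq\frac{15}8\iint\varphi|\nabla F|^2-\frac{C\eps_0\sigma}{r^2}\,Q-C\iint\chi^4f .
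\]
The second inequality in \eqref{bochner} gives $(Q')^2\leq3Q\iint\varphi|\nabla F|^2$. H\"older's inequality and $f\leq r^{-4}$ give $\iint\chi^4f\leq CQ^{5/8}r^{-3/2}$. Consequently $w=Q^{3/8}$ satisfies, where it is positive,
\[
w''+\frac3rw'\geq-\frac{C\eps_0\sigma}{r^2}\,w-Cr^{-3/2}.
\]
In terms of $y=rw$ and $s=\log r$, this reads $y_{ss}\geq(1-C\eps_0\sigma)y-Cr^{3/2}$.

Let $4h\leq r_1\leq r\leq\eta$, and apply Lemma \ref{lem:ode} on $[\log r_1,\log\eta]$. Since $w(\eta)\leq C\eta^{3/4}$, we get
\[
w(r)\leq C\big(w(r_1)(r_1/r)^2+\eta^{1/2}\big).
\]
Raising this to the power $4/3$ and multiplying by $r^2$,
\begin{equation}\label{outer}
a(r)\leq C\big(a(r_1)(r_1/r)^{2/3}+\eta^{2/3}r^2\big).
\end{equation}
By hypothesis \eqref{outer} also holds for $\eta\leq r\leq1$.

\medskip\noindent\emph{Step 3: sharp decay of the transverse curvature.}
Put $r_2=\sqrt h/2$ and fix $t$ with $|t|\leq5/4$. Let $B$ be the restriction of $F$ to the slice $\R^4\times\{t\}$, and consider radii $4h\leq r\leq r_2$. Write $D$ for the gauge-covariant derivative formed with the Euclidean metric.

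The Yang-Mills equation says that $j_a=\sum_bD_bB_{ba}$ equals $-D_tE_a$ plus terms of the form $(g^{-1}-g_0^{-1})\#DF$ and $\partial g\#F$. By Lemma \ref{lem:E},
\begin{equation}\label{source}
r^3|j|+r^4|Dj|\leq Cp,\qquad\text{where }\ p=e(r,t)+r^2 .
\end{equation}

Identify $\R^4\setminus\{0\}$ conformally with $\R\times S^3$, and write
\[
B=ds\wedge\alpha+*\beta,
\]
where $\alpha$ and $\beta$ are bundle-valued one-forms on $S^3$. Then $|\alpha|^2+|\beta|^2=r^4|B|^2$. Let $\mathcal L=*d_A$ on $S^3$, which is a symmetric operator. The Bianchi identity on the slice and the equation for $j$ become
\[
D_s\beta=\mathcal L\alpha,\qquad d_A^*\beta=0,\qquad D_s\alpha=\mathcal L\beta+j_1,\qquad d_A^*\alpha=j_0 .
\]
By \eqref{source}, $j_0$, $j_1$ and their first covariant derivatives on the cylinder are bounded by $Cp$.

Put $\xi=(\alpha,\beta)$ and $b(r,t)=\|\xi\|_{L^2(S^3)}$. The commutator $[D_s,\mathcal L]$ is an algebraic operator of norm at most $C|\alpha|\leq C\eps_0\sigma$. Therefore
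\[
|D_s^2\xi-\mathcal L^2\xi|\leq C\eps_0\sigma|\xi|+Cp .
\]
Moreover $\|d_A^*\alpha\|^2=\langle\alpha,d_Aj_0\rangle\leq Cpb$, so Lemma \ref{lem:GM} gives
\[
\|\mathcal L\xi\|^2\geq(4-C\eps_0\sigma)b^2-Cpb .
\]
Where $b>0$ we have $b\,b_{ss}\geq\langle D_s^2\xi,\xi\rangle$, and hence
\[
b_{ss}\geq(4-C\eps_0\sigma)b-Cp .
\]
As $b(4h,t)\leq C$, Lemma \ref{lem:ode} yields
\[
b(r,t)\leq C\Big(\frac{h^2}{r^2}+b(r_2,t)\frac{r^2}{r_2^2}+\int_{4h}^{r_2}\min\Big\{\frac r{r'},\frac{r'}r\Big\}^2p(r',t)\,\frac{dr'}{r'}\Big).
\]

We now take norms in $L^2(\varphi\,dt)$. By \eqref{kin} and Fubini's theorem, $\|p(r',\cdot)\|\leq Ch$ for every $r'\in[4h,r_2]$. The remaining components of $F$ satisfy $r^2|E|\leq Cp$ by Lemma \ref{lem:E}. Thus
\begin{equation}\label{inner}
a(r)\leq C\Big(\frac{h^2}{r^2}+h+a(r_2)\frac{r^2}{r_2^2}\Big)\qquad\text{for }4h\leq r\leq r_2 .
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
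Let $r_1=r_2/m$, with $m$ a large constant. If $\eta_0$ is small in terms of $m$, then $r_1\geq4h$. By \eqref{outer} and \eqref{inner},
\[
a(r_2)\leq C\big(a(r_1)+h\big)\leq Cm^2h+Cm^{-2}a(r_2).
\]
Fixing $m$ large gives $a(r_2)\leq Ch$. Now \eqref{sharp} follows from \eqref{inner} for $r\leq r_2$, and from \eqref{outer} with $r_1=r_2$ for $r\geq r_2$.\eop

\section{Stationary fields and their limits}\label{sec:fields}

\subsection{Generalised Yang-Mills fields}

\begin{defi}\label{def:gen}
A \emph{generalised Yang-Mills field} on $M$ is a triple $(A,S,P)$. Here $S$ is a closed set, $A$ is a smooth Yang-Mills connection over $M\setminus S$, and $P$ is a Radon measure on $M$ with values in nonnegative symmetric two-tensors. Writing
\[
\mu=\tfrac12\tr P,\qquad T=\mu g-2P,\qquad\theta(x,r)=r^{-1}\mu(B_r(x)),
\]
we require that:
\begin{enumerate}
\item[(a)] $P=P_A\,dV$ on $M\setminus S$;
\item[(b)] $\int\langle T,\nabla X\rangle=0$ for all smooth compactly supported vector fields $X$;
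\item[(c)] $\Theta(x):=\lim_{r\to0}\theta(x,r)\geq\eps_*$ for all $x\in S$.
\end{enumerate}
\end{defi}

A stationary Yang-Mills field gives an example with $P=P_A\,dV$. So does a limit of smooth connections as in Theorem \ref{thm:limit}, with $P$ a subsequential limit of $P_{A_i}\,dV$. Under magnification by a factor $1/\ell$, the measures are divided by $\ell$ and $|F|$ is multiplied by $\ell^2$, so $\theta$ is unchanged.

Note that $\tr T=\mu$. Let $r$ be the distance from $x$, and test (b) with radial multiples of $r\nabla r$. On a small geodesic ball whose curvature is bounded by $\kappa$, this gives Price's monotonicity formula \cite{Pr}: the function $e^{C\kappa R^2}\theta(x,R)$ is nondecreasing in $R$, and
\begin{equation}\label{mono}
e^{C\kappa R^2}\theta(x,R)-\Theta(x)\geq2\int_{B_R(x)\setminus\{x\}}\frac{P(\nabla r,\nabla r)}r .
\end{equation}
In particular the limit in (c) exists everywhere, and it vanishes off $S$.

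We also need $\eps$-regularity. There are $\eps_1>0$ and $C$, depending on $G$ and $\eps_*$, such that for metrics close to the Euclidean one at scale $r$,
\begin{equation}\label{epsreg}
\theta(x,r)\leq\eps_1\quad\Longrightarrow\quad S\cap B_{r/2}(x)=\emptyset\ \text{ and }\ r^4\sup_{B_{r/4}(x)}|F|^2\leq C\theta(x,r).
\end{equation}
The first conclusion follows from (c) and monotonicity. The second is then the estimate of Uhlenbeck and Nakajima for smooth connections \cite{Na,Ti}.

In the coordinates of Section \ref{sec:pde} we put
\[
\cE=P(\partial_t,\partial_t),
\]
so that $\cE=|E|^2dV$ off $S$. For a $\kappa$-flat metric,
\begin{equation}\label{traces}
T^{tt}=\mu-2\cE+O(\kappa|z|^2)\mu,\qquad\sum_aT^{aa}=2\cE+O(\kappa|z|^2)\mu .
\end{equation}
Condition (b) says that for every smooth compactly supported one-form $X_jdx^j$,
\begin{equation}\label{coord}
\Big|\int\partial_iX_j\,dT^{ij}\Big|\leq C\kappa\int|z|\,|X|\,d\mu .
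\end{equation}

\subsection{Limits at points of almost constant density ratio}

Consider a sequence of generalised Yang-Mills fields on domains exhausting $\R^5$, with metrics converging locally in $C^2$ to $g_0$. We say that the sequence is \emph{pinched} at $x$, with density $\Theta$, if $\Theta_i(x)\to\Theta$ and $\theta_i(x,R)\to\Theta$ for every $R>0$. After passing to a subsequence, the measures $P_i$ converge weakly to a measure $P$. We define $\mu$, $T$ and $\cE$ from $P$ as before. Let $\mathbf e=(0,1)$ be the unit vector along the axis.

\begin{lemma}\label{lem:cone}
Suppose that the sequence is pinched at $0$ with density $\Theta$. Then in polar coordinates $\mu=dr\otimes m$, where $m$ is a measure on $S^4$ of mass $\Theta$ and barycentre zero. If in addition either
\begin{enumerate}
\item[(1)] the sequence is pinched at $\mathbf e$, or
\item[(2)] $m(\{\mathbf e\})\geq\Theta/2$,
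\end{enumerate}
then $\mu=\frac\Theta2\cH^1|_{\{z=0\}}$ and $\cE=0$.
\end{lemma}

\pf{Lemma \ref{lem:cone}}
By \eqref{mono} we have $P(x,x)=0$, and so $P(x,\cdot)=0$ because $P$ is nonnegative. The limit $T$ is divergence free. Testing with $f(x)x$ gives
\begin{equation}\label{dil}
\int(f+x\cdot\nabla f)\,d\mu=0\qquad\text{for all }f\in C_c^\infty(\R^5).
\end{equation}
This means that $\mu=dr\ot\!\!imes m$ for some measure $m$, and its mass is $\mu(B_1)=\Theta$. Testing with $\chi(|x|)v$, where $v$ is a constant vector, shows that $\int\omega\,dm(\omega)=0$.

In case (1), \eqref{dil} also holds with $x-\mathbf e$ in place of $x$. Subtracting, we find that $\mu$ is invariant under translations in $t$. Then $\int\partial_t(tf)\,d\mu=0$, and \eqref{dil} reduces to $\int z\cdot\nabla_zf\,d\mu=0$. Hence $\mu$ is supported on the axis.

In case (2), the part of $m$ off $\mathbf e$ has mass at most $\Theta/2$, and its first moment has length at least $\Theta/2$. It is therefore a point mass at $-\mathbf e$.

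In both cases $m=\frac\Theta2(\delta_{\mathbf e}+\delta_{-\mathbf e})$. On the axis, $P(x,x)=t^2\cE$. So $\cE=0$.\eop

\section{The singular set}\label{sec:sing}

Let $p$ and $q$ be nearby points. Take Fermi coordinates about the shortest geodesic joining them, magnified so that $p=(0,0)$ and $q=(0,1)$, and put
\[
\delta(t)=\min\{t,1-t\}.
\]
We call the segment from $p$ to $q$ \emph{clean} if the following three conditions hold.
\begin{itemize}
\item The intersection of $S$ with $\{|z|\leq\delta(t)/4,\ 0<t<1\}$ is exactly the open segment.
\item The restriction of $\mu$ to the open segment is a positive constant multiple of arclength.
\item $|F|$ is bounded near each point of the open segment.
\end{itemize}

\begin{thm}\label{thm:two}
For every $\Lambda<\infty$ there is $\eps=\eps(G,\eps_*,\Lambda)>0$ with the following property. Let $g$ be a metric on $B_1\subset\R^5$ with $\|g-g_0\|_{C^{10}}\leq\eps$, and let $(A,S,P)$ be a generalised Yang-Mills field on $B_1$ with $\mu(B_1)\leq\Lambda$. If $p,q\in S\cap B_\eps$ are distinct and
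\[
\min\{\Theta(p),\Theta(q)\}>\mu(B_1)-\eps,
\]
then the segment from $p$ to $q$ is clean.
\end{thm}

\subsection{Localisation along the segment}

We work in the coordinates just described. By monotonicity, $\theta\leq C\Lambda$ on all the balls that we consider. From now on constants may depend on $G$, $\eps_*$ and $\Lambda$.

For $0<t<1$, let
\[
Z_t=\{(z,t'):|z|\leq\delta(t)/4,\ |t'-t|\leq\delta(t)/2\}.
\]
Translating $Z_t$ and magnifying it by $4/\delta(t)$ turns it into $Z$. We call the resulting field on $Z$ the \emph{normalised field} at $t$. For $0<h<1$, consider the following conditions on it:
\begin{align*}
(\mathrm a_h)\quad&\text{the set $Z\cap\{|z|\geq h\}$ does not meet $S$, and $|z|^2|F|\leq\eps_0$ there};\\
(\mathrm b_h)\quad&\cE\big(Z\cap\{|z|\leq\sqrt h\}\big)\leq h^2 .
\end{align*}
Let $\hh(t)$ be the least $h_0\in[0,1]$ such that both conditions hold for all $h\in(h_0,1)$. This is the relative thickness of the tube at $t$.

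We say that $t$ is \emph{$\eta$-good} if $\hh(t)\leq\eta^2$ and the normalised field satisfies $|F|\leq\eta$ on $Z\cap\{|z|\geq\eta\}$.

\subsection{Convexity of the second moment}

\begin{prop}\label{prop:improve}
There are $L>1$ and $\eta\in(0,\eps_0)$ with the following property. Let $g$ be $\eta$-flat, let $0<t_0<1$, and let $0<h\leq2\eta^2$. Suppose that every $t$ with $\delta(t)\geq\delta(t_0)/L$ is $\eta$-good and satisfies
\[
\hh(t)\leq h\,\big(\delta(t_0)/\delta(t)\big)^{3/4}.
\]
Then $\hh(t_0)\leq h/4$.
\end{prop}

\pf{Proposition \ref{prop:improve}}
We choose $L$ large first and then $\eta$ small. Constants $C$ and $c$ are independent of $L$, while $C_L$ may depend on it. We write $o(h^2)$ for a quantity bounded by $h^2$ times a factor that tends to zero as $\eta\to0$, for fixed $L$ and uniformly in $h$.

By symmetry we may assume that $t_0\leq1/2$. Magnify by $1/t_0$. Then $t_0=1$, the point $q$ becomes $(0,\tau)$ with $\tau\geq2$, and $\delta(t)=\min\{t,\tau-t\}$. The metric is still $\eta$-flat. Put
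\[
t_-=1/L,\qquad t_+=\min\{L,\tau-1/L\},\qquad J_t=[t-\delta(t)/4,\ t+\delta(t)/4].
\]
Let $J$ be the union of the intervals $J_t$ over $t_-\leq t\leq t_+$. It is covered by at most $C_L$ of them. We shall cut off at the radius
\[
\rho=\eta^{-1/6}\sqrt h .
\]
Note that $\rho\to0$ as $\eta\to0$, and that $\rho^6=h^3/\eta=o(h^2)$.

\medskip\noindent\emph{Step 1: estimates in the tube.}
For $t\in[t_-,t_+]$, apply Theorem \ref{thm:tail} to the normalised field at $t$, with parameters $2h\delta(t)^{-3/4}$ and $2L^{1/2}\eta$. At radii comparable to $\rho$, the right side of \eqref{sharp} is at most
\[
C_Lh\big(\eta^{1/3}+\eta^{1/9}+\eta^{1/3}\big).
\]
Integrating the square of \eqref{sharp} against $dr/r$, we get
\begin{equation}\label{shell}
\mu\big(\{\rho\leq|z|\leq2\rho,\ t\in J\}\big)=o(h^2).
\end{equation}
Using condition (b$_h$) as well, with the parameter $2h\delta(t)^{-3/4}$, we get
\begin{equation}\label{Ebound}
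\cE\big(\{|z|\leq4\rho,\ t\in J\}\big)\leq C_Lh^2 .
\end{equation}

Next integrate the square of \eqref{sharp} against $r\,dr$. On the remaining core, where \eqref{sharp} is not available, use $\mu(Z)\leq C$. In the normalised field, the core and the term $h^2/r^2$ together contribute at most $C(h\delta(t)^{-3/4})^2$ to the second moment. The other terms contribute at most $C_L\rho^2h^2$. Scaling back,
\begin{equation}\label{moment}
\frac1{|J_t|}\int_{\{|z|\leq2\rho\}\times J_t}|z|^2\,d\mu\leq Ch^2\delta(t)^{1/2}+o(h^2).
\end{equation}

\medskip\noindent\emph{Step 2: convexity.}
Let $\psi(z)=\frac12|z|^2\zeta(|z|/\rho)$, where $0\leq\zeta\leq1$ is smooth, $\zeta=1$ on $[0,1]$, and $\zeta=0$ on $[2,\infty)$. Let $I$ and $K$ be the push-forwards to the interior of $J$, under $(z,t)\mapsto t$, of the measures $\psi\,T^{tt}$ and $\cE|_{\{|z|\leq\rho\}}$.

For a test function $\phi(t)$, apply \eqref{coord} to the one-form
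\[
X=\phi\,d\psi-\dot\phi\,\psi\,dt .
\]
The mixed terms cancel, leaving
\[
\partial_iX_j\,T^{ij}=\phi\,\partial_a\partial_b\psi\,T^{ab}-\ddot\phi\,\psi\,T^{tt}.
\]
We have $\partial_a\partial_b\psi=\delta_{ab}$ for $|z|\leq\rho$, and $|\partial^2\psi|\leq C$ everywhere. By \eqref{traces} and \eqref{shell}, the first term integrates to $2\int\phi\,dK$, up to an error that is controlled by the shell $\{\rho\leq|z|\leq2\rho\}$ and by the metric.

All errors coming from the metric are bounded by
\[
C\eta\int_{\{|z|\leq2\rho\}}(|\phi|+|\dot\phi|)\,|z|^2\,d\mu .
\]
So \eqref{shell} and \eqref{moment} give, in the sense of distributions,
\[
I''=2K+\nu_1+\nu_2',
\]
where $\nu_1$ and $\nu_2$ are measures of total variation $o(h^2)$. It follows that $I$ is a function, and that there is a convex function $\tilde I$ with
\[
\tilde I''=2K,\qquad\|I-\tilde I\|_{L^\infty(J)}=o(h^2).
\]

By \eqref{moment}, each of the intervals $J_{t_\pm}$ contains a point at which
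\[
\tilde I\leq Ch^2\delta(t_\pm)^{1/2}+o(h^2).
\]
Now $\delta(t_-)=1/L$. At the other end, either $\delta(t_+)=1/L$, or else $t_+=L$ and $\delta(t_+)\leq L$. In the latter case the value at the right-hand point enters the convexity inequality on $[1/4,7/4]$ with weight at most $C/L$. In both cases,
\begin{equation}\label{upper}
I\leq CL^{-1/2}h^2+o(h^2)\qquad\text{on }[1/4,7/4].
\end{equation}

\medskip\noindent\emph{Step 3: the negative part of $I$.}
For $t$ in a fixed neighbourhood of $[1/4,7/4]$, the hypothesis on $\hh$ shows that $A$ is smooth, with $|z|^2|F|\leq\eps_0$, in the region $h\leq|z|\leq4\rho$. By \eqref{Ebound} we have $e(r,t)^2\leq C_Lh^2/r$ for $2h\leq r\leq2\rho$. Lemma \ref{lem:E} therefore gives, on every slice with $t\in[1/4,7/4]$,
\[
\int_{2h\leq|z|\leq2\rho}|z|^2|E|^2\,dz\leq C\int_{2h}^{2\rho}r^2\big(e(r,t)^2+r^4\big)\frac{dr}r\leq C_L\rho h^2+C\rho^6=o(h^2).
\]
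Also by \eqref{Ebound}, the integral of $|z|^2$ with respect to $\cE$ over $\{|z|\leq2h,\ t\in J\}$ is at most $C_Lh^4$.

By \eqref{traces}, $T^{tt}\geq\frac12\mu-2\cE$. Hence the negative part of $I$ has integral $o(h^2)$ over $[1/4,7/4]$. Moreover, for every interval $J'\subset[1/4,7/4]$ of length at least $h/8$,
\begin{equation}\label{lower}
\frac1{|J'|}\int_{J'}I\geq\frac1{4|J'|}\int_{\{|z|\leq\rho\}\times J'}|z|^2\,d\mu-o(h^2).
\end{equation}

\medskip\noindent\emph{Step 4: the improvement.}
In the present units, $Z_{t_0}=\{|z|\leq1/4,\ 1/2\leq t\leq3/2\}$. Since $\hh(t_0)\leq h$, it is enough to verify $(\mathrm a_{h'})$ and $(\mathrm b_{h'})$ for $h/4<h'\leq h$.

Suppose that $(\mathrm a_{h'})$ fails. Then there is a point $y=(z_y,t_y)\in Z_{t_0}$, with $r:=|z_y|\in[h/16,h/4]$, such that either $y\in S$ or $r^2|F(y)|>\eps_0$. By \eqref{epsreg}, $\mu(B_{r/2}(y))\geq cr$. Apply \eqref{lower} with $J'=[t_y-r,t_y+r]$. The mean value of $I$ on $J'$ is then at least $ch^2-o(h^2)$. This contradicts \eqref{upper} when $L$ is large and $\eta$ is small.

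Finally, \eqref{upper} and Step 3 give
\[
\|\tilde I\|_{L^1(1/4,7/4)}\leq CL^{-1/2}h^2+o(h^2).
\]
Test the equation $\tilde I''=2K$ with a fixed nonnegative cut-off function, supported in $(1/4,7/4)$ and equal to $1$ on $[1/2,3/2]$. This gives
\[
K([1/2,3/2])\leq CL^{-1/2}h^2+o(h^2).
\]
As $\rho\geq\sqrt h$, condition $(\mathrm b_{h'})$ follows for large $L$ and small $\eta$.\eop

\subsection{Proof of Theorem \ref{thm:two}}

Fix $L$ and $\eta$ as in Proposition \ref{prop:improve}, and write ``good'' for ``$\eta$-good''. Take any sequence of fields and points $p_i,q_i$ satisfying the hypotheses with $\eps=\eps_i\to0$. It suffices to show that, along a subsequence, the segments are clean.

We may assume that $\mu_i(B_1)\to\Theta$. By monotonicity, $\Theta\in[\eps_*,\Lambda]$. Pass to the magnified Fermi coordinates. The metrics are then $\kappa_i$-flat on $\{|z|\leq1,\ |t|\leq2\}$, with $\kappa_i\to0$, and they converge locally to $g_0$.

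By monotonicity, the sequence is pinched at both $0$ and $\mathbf e$, with density $\Theta$. It remains pinched, at the centre of magnification, if we magnify further about either of these points. Lemma \ref{lem:cone} gives
\begin{equation}\label{line}
\mu_i\to\tfrac\Theta2\cH^1|_{\{z=0\}},\qquad\cE_i\to0 .
\end{equation}
By \eqref{epsreg}, on compact sets off the axis $A_i$ is smooth for large $i$, and $F_i\to0$ uniformly. Hence, for each $\delta_0>0$, every $t$ with $\delta(t)\geq\delta_0$ is good once $i$ is large.

Let $s=s_i$ be the supremum of $\delta(t)$ over all $t$ that are not good, with $s=0$ if there are none. Then $s_i\to0$. From now on we usually omit the index $i$.

\medskip\noindent\emph{Step 1: decay of the thickness.}
We claim that
\begin{equation}\label{decay}
\hh(t)\leq C_1\big(s/\delta(t)\big)^{3/4}\qquad\text{whenever }\delta(t)>s .
\end{equation}
Let $H$ be the supremum of $\hh(t)\delta(t)^{3/4}$ over these $t$, and suppose that $H>0$. Choose $t_0$ at which this quantity exceeds $H/2$, and put $h=H\delta(t_0)^{-3/4}$. Then
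\[
h<2\hh(t_0)\leq2\eta^2 .
\]
If $\delta(t_0)>Ls$, then Proposition \ref{prop:improve} applies and gives $\hh(t_0)\leq h/4$, a contradiction. So $\delta(t_0)\leq Ls$, and $H\leq2\eta^2(Ls)^{3/4}$. This proves \eqref{decay}, with $C_1=L^{3/4}$.

\medskip\noindent\emph{Step 2: $s_i=0$ for large $i$.}
Suppose instead that $s_i>0$ along a subsequence. By symmetry we may assume that there are $t_i\in[s_i/2,s_i]$ which are not good. Magnify by $1/s_i$ about $0$. By Lemma \ref{lem:cone}, a subsequence of the magnified measures converges to $\mu_\infty=dr\otimes m$. We shall show that
\begin{equation}\label{atom}
m(\{\mathbf e\})\geq\Theta/2 .
\end{equation}
Given this, case (2) of Lemma \ref{lem:cone} shows that \eqref{line} holds for the magnified sequence too. As before, it follows that $t_i$ is good for large $i$, which is a contradiction.

To prove \eqref{atom} we carry the flux of $T^{tt}$ from scale $1$ down to scale $s$. Fix a large number $n$. For $ns\leq t\leq1/2$, put
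\[
\hat h(t)=2C_1(s/t)^{3/4}+t/n,\qquad\varrho(t)=t\,\hat h(t)^{1/4}.
\]
Then $\hat h$ is small, $|\dot\varrho|\leq1$, and $\hat h(t)>\hh(t)$. By \eqref{crude}, applied to the normalised field at $t$,
\[
|z|^2|F(z,t)|\leq C\hat h(t)^{3/8}\qquad\text{for }\varrho(t)\leq|z|\leq2\varrho(t).
\]

Let $\phi_0$ be a smooth nondecreasing function, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
\[
\phi(t)=\phi_0(t/ns)\big(1-\phi_0(4t)\big).
\]
Apply \eqref{coord} to $X=\phi(t)\,\zeta(|z|/\varrho(t))\,dt$, with $\zeta$ as in the proof of Proposition \ref{prop:improve}. This gives
\[
\Big|\int\dot\phi\,\zeta(|z|/\varrho)\,dT^{tt}\Big|\leq C\int_{ns}^{1/2}\frac{\hat h^{3/4}}{\varrho}\,dt+C\kappa_i\leq Cn^{-3/8}+C\kappa_i .
\]

The derivative $\dot\phi$ is supported in $[ns,2ns]\cup[1/4,1/2]$. On $[1/4,1/2]$, the radius $\varrho$ is bounded below independently of $i$. So by \eqref{line} and \eqref{traces}, this interval contributes $-\Theta/2$ in the limit $i\to\infty$. On $[ns,2ns]$ we have $\dot\phi\geq0$, and for large $i$ also $\varrho\leq Cn^{-3/16}t$. Moreover $T^{tt}\leq(1+C\kappa_i)\mu$.

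Let $i\to\infty$ and use the homogeneity of $\mu_\infty$. We obtain
\[
\int_{\{|z|\leq Cn^{-3/16}t\}}\dot\phi_0(t)\,d\mu_\infty\geq\frac\Theta2-Cn^{-3/8}.
\]
Letting $n\to\infty$ gives \eqref{atom}.

\medskip\noindent\emph{Step 3: conclusion.}
For large $i$ we now have $s=0$, and so $\hh\equiv0$ by \eqref{decay}. Thus within each $Z_t$ the set $S$ is contained in the axis, and $\cE$ gives no mass to the axis. Letting $h\to0$ in \eqref{crude}, we see that each normalised field satisfies
\begin{equation}\label{half}
|F|\leq C|z|^{-1/2}\qquad\text{for }0<|z|\leq1,\ |t|\leq3/2,
\end{equation}
with $C$ independent of $i$.

Apply \eqref{coord} to $\phi(t)\,\zeta(|z|/r)\,dt$, where $\phi\in C_c^\infty(0,1)$, and let $r\to0$. By \eqref{half} and \eqref{traces}, the integral of $\dot\phi$ over the axis with respect to $\mu$ is zero. So on the open segment $\mu=c_i\,dt$ for a constant $c_i$. By \eqref{line} and \eqref{half}, $c_i\to\Theta/2>0$. In particular the whole open segment lies in $S$ when $i$ is large.

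It remains to bound $F$. Consider a normalised field. By \eqref{sub} and \eqref{half}, the function $u=|F|^{2/3}$ satisfies
\[
u\leq C|z|^{-1/3},\qquad\Delta_gu\geq-C|z|^{-5/6}\ \text{ where }u>0 .
\]
So $u+C'|z|^{7/6}$ is strictly subharmonic there, for a large constant $C'$. Let $R_\pm$ now denote the Euclidean distance to $(0,\pm3/2)$. For $\lambda>0$, the function
\[
C''\big(R_+^{-1/3}+R_-^{-1/3}\big)+\lambda|z|^{-1}
\]
is superharmonic off the axis. If $C''$ is large, it exceeds $C'|z|^{7/6}$ everywhere in $\{|z|\leq1,\ |t|\leq3/2\}$. It also exceeds $u+C'|z|^{7/6}$ on the boundary of this cylinder, and near the axis. Apply the maximum principle and let $\lambda\to0$. It follows that $u$ is bounded for $|t|\leq1$. Hence the segment is clean.\eop

\subsection{Proof of Theorems \ref{thm:main} and \ref{thm:limit} and Corollary \ref{cor:free}}

Let $(A,S,P)$ be a generalised Yang-Mills field, and let $x\in S$ with $\Theta(x)\leq\Lambda$. Take $\eps\leq1$ from Theorem \ref{thm:two}, applied with $\Lambda+1$. In normal coordinates about $x$, magnified sufficiently, we have
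\[
\|g-g_0\|_{C^{10}(B_1)}\leq\eps,\qquad\mu(B_1)<\Theta(x)+\eps/2 .
\]
Theorem \ref{thm:two} therefore gives the following.

\begin{quote}
$(\ast)$ The point $x$ has a neighbourhood in which any two distinct points of $S$ of density greater than $\Theta(x)-\eps/2$ are joined by a clean segment.
\end{quote}

\pf{Theorem \ref{thm:main}}
For a stationary field, $\mu=|F|^2dV$ gives no mass to a segment. So there are no clean segments. By $(\ast)$, all other singular points near $x$ have density at most $\Theta(x)-\eps/2$. This is the second assertion.

In particular, every $x\in S$ is the unique maximum point of $\Theta$ in some member of a fixed countable base of the topology of $M$. Hence $S$ is at most countable.\eop

\pf{Theorem \ref{thm:limit}}
Let $S_1$ be the set of points of $S$ that have a neighbourhood as in the statement. It is relatively open in $S$, and it contains the interior of every clean segment. We must show that $S_0=S\setminus S_1$ is at most countable.

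By $(\ast)$, the set $S$ is the union of countably many sets
\[
\Sigma=\{y\in S\cap U:\Theta(y)>\vartheta\},
\]
with $U$ in a countable base and $\vartheta$ rational, such that any two points of $\Sigma$ are joined by a clean segment.

Fix such a set $\Sigma$ and a point $x\in\Sigma$. Two clean segments starting at $x$ either have the same initial direction or make an angle of at least $\arctan(1/4)$. So the segments from $x$ to the other points of $\Sigma$ have only finitely many directions. In each direction, every point of $\Sigma$, except possibly a farthest one, is interior to a clean segment. Thus $\Sigma\setminus S_1$ is finite.\eop

\pf{Corollary \ref{cor:free}}
Near a point of $\Gamma\setminus S$, choose a gauge in which $A_5=0$. The boundary condition then says that $\partial_5A_k=0$ on $\Gamma$ for $k\leq4$. The Yang-Mills equation expresses $\partial_5^2A_k$ in terms of $A$ and its tangential derivatives. Differentiating it shows, by induction, that all $x_5$-derivatives of $A$ of odd order vanish on $\Gamma$. So the even reflection of $A$ is a smooth Yang-Mills connection.

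The transition functions between two such gauges do not depend on $x_5$. The local reflections therefore glue to a connection on $B_1$, defined off the union of $S$ and its mirror image.

Any test vector field on $B_1$ is the sum of a part that is invariant under the reflection and a part that changes sign. The first part is tangent to $\Gamma$, so it satisfies \eqref{stat} by hypothesis. The second satisfies \eqref{stat} by symmetry. The reflected connection is thus a stationary Yang-Mills field, and Theorems \ref{thm:TT} and \ref{thm:main} apply to it.\eop

\appendix

\section{Three classical inequalities}

The first is a refined Kato inequality; see \cite{Ra,CGH}.

\begin{lemma}\label{lem:kato}
A smooth Yang-Mills connection in dimension five satisfies
\[
\big|\nabla|F|^2\big|^2\leq3|F|^2|\nabla F|^2 .
\]
\end{lemma}

\begin{proof}
At a given point choose an orthonormal frame $e_0,\dots,e_4$ such that $\nabla|F|^2$ is a multiple of $e_0$. For $a,b\geq1$, the Yang-Mills equation and the Bianchi identity give
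\[
\nabla_0F_{0a}=-\sum_{b\neq0,a}\nabla_bF_{ba},\qquad\nabla_0F_{ab}=\nabla_aF_{0b}-\nabla_bF_{0a}.
\]
Each right-hand side has at most three terms. Each component of $\nabla_cF$ with $c\geq1$ occurs at most once among them. Hence
\[
|\nabla_0F|^2\leq3\big(|\nabla F|^2-|\nabla_0F|^2\big).
\]
The claim follows because $\big|\nabla|F|^2\big|\leq2|F|\,|\nabla_0F|$.
\end{proof}

The second is the argument of \cite{GM}, with coefficients in a bundle.

\begin{lemma}\label{lem:GM}
Let $A$ be a connection on the unit sphere $S^3$, and let $\omega$ be a one-form with values in the adjoint bundle. Then
\[
\|d_A\omega\|^2\geq\big(4-C\sup|F_A|\big)\|\omega\|^2-2\|d_A^*\omega\|^2 .
\]
\end{lemma}

\begin{proof}
The Weitzenb\"ock formula gives
\[
\|d_A\omega\|^2+\|d_A^*\omega\|^2\geq\|\nabla\omega\|^2+\big(2-C\sup|F_A|\big)\|\omega\|^2 .
\]
Combine this with the pointwise inequality $|\nabla\omega|^2\geq\frac12|d_A\omega|^2$.
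\end{proof}

The third is a comparison principle for an ordinary differential inequality with an integrable potential.

\begin{lemma}\label{lem:ode}
Let $k>0$, and let $V\geq0$ and $f>0$ be continuous on $[s_0,s_1]$, with $\int V\leq k$. Let $y\geq0$ be continuous, and suppose that wherever $y>0$ it is $C^2$ and satisfies $y''\geq(k^2-V)y-f$. Then $y\leq2Y$, where
\[
Y(s)=y(s_0)e^{-k(s-s_0)}+y(s_1)e^{-k(s_1-s)}+\frac1{2k}\int_{s_0}^{s_1}e^{-k|s-s'|}f(s')\,ds'.
\]
\end{lemma}

\begin{proof}
Put
\[
W(s)=Y(s)+\frac1{2k}\int_{s_0}^{s_1}e^{-k|s-s'|}V(s')y(s')\,ds'.
\]
Then $W''=k^2W-f-Vy$, and $W\geq y$ at both endpoints. So $y\leq W$ by the maximum principle. Since $Y(s')\leq e^{k|s-s'|}Y(s)$, it follows that $\sup(y/Y)\leq1+\frac12\sup(y/Y)$.
\end{proof}

\end{document}
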